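\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\Af{{\mathfrak A}}
\newcommand\Cpx{{\mathbf C}}
\newcommand\Ints{{\mathbf Z}}
\newcommand\Rats{{\mathbf Q}}
\newcommand\Eb{{\mathbf E}}
\newcommand\Pb{{\mathbf P}}
\newcommand\Ac{{\mathcal A}}
\newcommand\Dc{{\mathcal D}}
\newcommand\Tc{{\mathcal T}}
\newcommand\Wc{{\mathcal W}}
\newcommand\Cr{C^*_r}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Stab{\operatorname{Stab}}

\title[Graphs of free groups]{Reduced $C^*$--algebras of graphs of free groups are MF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the reduced $C^*$--algebra of a countable group is MF whenever the group acts on a tree with free vertex stabilizers.
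No condition is placed on the edge groups.
Thus the regular representation is a strong limit of finite dimensional approximate representations
for the simple groups of Burger and Mozes, for $SL_2(\Ints[1/p])$ and for all free--by--cyclic groups.
The proof resembles a tiling method of Collins and Dykema, with free in place of amenable amalgamated subgroups,
and the operator norm in place of the Hamming distance.
\end{abstract}

\maketitle

\section{Introduction}

The class of MF algebras is due to Blackadar and Kirchberg~\cite{BK}.
Roughly, a $C^*$--algebra is MF if its norm can be imitated by matrices.
It is a standing problem to decide for which countable groups $\Gamma$ the reduced $C^*$--algebra $\Cr(\Gamma)$ is MF;
see the survey~\cite{Ma}.
Haagerup and Thorbj\o rnsen~\cite{HT} proved that free groups have this property.
It is also known for amenable groups~\cite{TWW}, for their semidirect products by free groups~\cite{RS},
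for amalgams of amenable groups over a common normal subgroup~\cite{Sc}, for limit groups~\cite{LM}
and, by work of Magee and Thomas~\cite{MT}, for all groups that virtually embed in right--angled Artin groups.
Gao, Kunnawalkam Elayavalli, Manzoor and Patchell~\cite{GKMP} have treated amalgams of the form $G*_H(H\times K)$
with $H$ separable in $G$.

These results leave a basic question unanswered:
is $\Cr(\Gamma)$ MF when $\Gamma$ is an arbitrary amalgamated free product or HNN extension of free groups?
When $\Gamma$ is hyperbolic and the edge groups are quasiconvex, this follows from~\cite{MT} and the work of Wise~\cite{Wi}.
But the finitely presented simple groups of Burger and Mozes~\cite{BM} are also amalgams of free groups.
They have no proper separable subgroups and no nontrivial finite dimensional representations,
and they have long been test cases for approximation properties (see~\cite{FGS} for a recent discussion).

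\medskip

Let us fix the terminology.
A separable $C^*$--algebra is {\em MF} if it embeds in
$\prod_kM_{n(k)}(\Cpx)\big/\bigoplus_kM_{n(k)}(\Cpx)$ for some positive integers $n(k)$.
Write $\lambda$ for the left regular representation.
For $\Cr(\Gamma)$, being MF amounts to the existence of maps $\phi_k:\Gamma\to U(n(k))$ such that
\[
\|\phi_k(\gamma\gamma')-\phi_k(\gamma)\phi_k(\gamma')\|\to0
\quad\text{and}\quad
\Big\|\sum x_\gamma\phi_k(\gamma)\Big\|\to\Big\|\sum x_\gamma\lambda(\gamma)\Big\|
\]
for all $\gamma,\gamma'\in\Gamma$ and all finitely supported families of scalars $(x_\gamma)$.
We will use the following standard facts.
The first comes from a diagonal argument, and the second from restricting and inducing regular representations.

\begin{prop}\label{prop:perm}
{\rm(i)} If the $C^*$--algebras $\Af_k$ are MF, then so is every separable $C^*$--subalgebra of $\prod_k\Af_k/\bigoplus_k\Af_k$.

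{\rm(ii)} If $\Cr(\Gamma)$ is MF, then so is $\Cr(\Gamma')$ whenever $\Gamma'$ is a subgroup of $\Gamma$
or contains $\Gamma$ with finite index.
\end{prop}

\medskip

We answer the question above affirmatively.
Our main result (Theorem~\ref{thm:main}) is that {\em $\Cr(\Gamma)$ is MF for every countable group $\Gamma$
having a finite index subgroup that acts on a tree with locally free vertex stabilizers.}
This covers all torsion--free lattices in products of two trees, the groups $SL_2(\Ints[1/p])$, and all free--by--free groups.
We know of no earlier example of a nonamenable finitely presented simple group,
or of an irreducible lattice of higher rank, whose reduced $C^*$--algebra is MF.

Our argument shares the use of a commutant with the proof by Collins and Dykema~\cite{CD} that soficity is preserved by amalgamation over
a monotileably amenable subgroup $H$.
(Monotileability was later removed in~\cite{ES} and~\cite{Pa}.)
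They cut the two approximate actions of $H$ into tiles, amplify until the actions agree on every tile,
and then conjugate one side by a random element of the commutant of the tile.
The errors along the boundaries of the tiles are harmless because they are few.

A nonabelian free group has no finite tiles with small boundary, so we use infinite ones.
They are the pieces left when a sparse, periodic set of edges is removed from the Cayley tree.
A single such cut changes little.
However, we show that many cuts, chosen one after another at random, destroy all long annuli in a graph of free groups.
Wise's malnormal special quotient theorem then lets us match the tiles, with finite covers in the role of amplification.
In the operator norm, it is not enough that the errors be few.
But ours are isolated, and each can be spread thinly over a large ball
by conjugating with an element of the commutant that varies slowly along the ball.
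Remark~\ref{rem:compare} compares the two constructions.

Several ideas are borrowed.
Coloring the pieces and gluing one color at a time comes from Agol's work~\cite{Ag}.
Huang and Wise~\cite{HuW} used the malnormal special quotient theorem to match finite covers in graphs of groups
that need not be hyperbolic, under a finiteness hypothesis that fails for irreducible lattices.
The slow conjugation is a version for trees of Berg's technique~\cite{Be}.
Exactness is used to pass limits of norms through tensor products, as in~\cite{HT} and~\cite{GKMP}.
The matrices themselves are supplied by~\cite{MT}.

\medskip

Section~\ref{sec:cuts} contains the probabilistic construction of the cuts, which is our main technical result.
In Section~\ref{sec:tiles} we match the tiles.
In Section~\ref{sec:MF} we pass to the operator norm, prove the main theorem and give its applications.

\section{Sparse cuts in free groups}
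\label{sec:cuts}

The goal of this section is Theorem~\ref{thm:cuts}.
It provides sparse cuts such that no long chain of conjugacies can avoid all of them.
The essential point is that the length of the chain does not depend on the number of cuts.

Throughout, $E$ and $F$ are nontrivial finitely generated free groups, and $\iota_-,\iota_+:E\to F$ are injective homomorphisms.
Fix a basis $S$ of $E$ and let $|g|$ denote word length.
The Cayley tree $T$ has an edge from $g$ to $gs$ for all $g\in E$ and $s\in S$, and $E$ acts on it from the left.
In any graph, the distance between two edges is the least distance between their endpoints.
A set of edges is {\em $R$--separated} if distinct members are at distance greater than $R$.

A {\em cut} is a set $D$ of edges of $T$ that is invariant under some finite index subgroup of $E$.
Its {\em tiles} are the components left when the edges in $D$ are removed and all vertices are kept.
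The {\em tile groups} of $D$ are the stabilizers in $E$ of the tiles, together with their conjugates.
Since $D$ comes from a finite quotient graph of $T$, the tile groups are finitely generated and form finitely many conjugacy classes.

A nontrivial element $g\in E$ {\em survives} $D$ if some translate of its axis contains no edge of $D$.
This property passes to conjugates and to positive powers.
If $g$ survives $D$, then some positive power of $g$ lies in a tile group.

A {\em chain} is a sequence $g_1,\ldots,g_\ell$ of nontrivial elements of $E$ such that, for every $i<\ell$,
one of $\iota_\pm(g_i)$ is conjugate in $F$ to one of $\iota_\pm(g_{i+1})$.

\begin{thm}\label{thm:cuts}
For every integer $R\ge1$ there is an integer $\ell\ge1$ with the following property.
For every $K\ge1$ there are cuts $D_1,\ldots,D_K$, each a union of two $R$--separated cuts, such that
whenever $g_1,\ldots,g_\ell$ is a chain and $\kappa_1,\ldots,\kappa_\ell\in\{1,\ldots,K\}$ are distinct,
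some $g_i$ does not survive $D_{\kappa_i}$.
\end{thm}

\begin{proof}
We will use two standard facts about free groups.
\begin{enumerate}[(F1)]
\item If $A$ and $B$ are finitely generated subgroups of a free group, then $A\cap xBx^{-1}$ is always finitely generated,
and it is nontrivial for only finitely many double cosets $AxB$. (See~\cite{St}.)
\item Let $A$ be free on a finite basis, with word length $|\cdot|_A$.
An injective homomorphism $\psi:A\to E$ is a quasi--isometric embedding.
So there is $c_0\ge1$ such that, for all $a\in A$, we have $c_0^{-1}|a|_A\le|\psi(a)|\le c_0|a|_A$, and
the segment $[1,\psi(a)]$ is within Hausdorff distance $c_0$ of the set of images of the prefixes of $a$.
\end{enumerate}
We also use the Lov\'asz local lemma~\cite[Ch.~5]{AS}, in this form.
Suppose that each of finitely many events is determined by some members of a family of independent random variables,
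has probability at most $p$, and shares a variable with at most $d$ of the events, itself included.
If $epd\le1$, then with positive probability none of the events occurs.

Given a finite index normal subgroup $N$ of $E$, mark each $N$--orbit of edges of $T$ with probability $1/2$, independently.
Let $D$ consist of the marked edges that have no other marked edge within distance $R$.
Then $D$ is a random $R$--separated cut.
Let $m_0$ be the number of edges within distance $R$ of a given edge, itself included, and define $\eta>0$ by
\[
e^{-2\eta}=(1-2^{-m_0})^{1/(2R+3)}.
\]
Suppose $I_1,\ldots,I_j$ are segments in $T$ at mutual distances greater than $2R+1$,
and that the edges within distance $R$ of their union lie in distinct $N$--orbits.
Then
\begin{equation}\label{eq:avoid}
\Pb\big(\text{no $I_i$ contains an edge of $D$}\big)\le\exp\Big(-2\eta\sum_i\operatorname{length}(I_i)\Big).
\end{equation}
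Indeed, select every $(2R+3)$rd edge of each segment, starting with the first.
The selected edges belong to $D$ independently, each with probability $2^{-m_0}$.
In each application of~\eqref{eq:avoid}, the segments lie in a ball whose radius is fixed before $N$ is chosen.
By residual finiteness, we can and will choose $N$ so that the hypothesis on orbits holds.

We first show that one cut suffices for subgroups of slow growth.

\begin{lemma}\label{lem:slow}
Consider finitely many finitely generated subgroups $B$ of $E$, each satisfying $\sum_{g\in B}e^{-\eta|g|}<\infty$.
Then there is an $R$--separated cut that no nontrivial element of any of them survives.
\end{lemma}
\begin{proof}
Let $\Wc_L$ be the set of words of length $L$ that can be read along the axes of nontrivial elements of these subgroups.
The axes of elements of $B$ lie in a bounded neighborhood of $B\subseteq T$,
and $B$ has $O(e^{\eta L})$ elements of length at most $L$.
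Hence $|\Wc_L|=O(e^{\eta L})$.

For $Ny\in N\backslash E$ and $w\in\Wc_L$, consider the event that $[y,yw]$ contains no edge of $D$.
Its probability is at most $e^{-2\eta L}$.
It depends on $O(L)$ of the marks, and each mark is involved in $O(L|\Wc_L|)$ of the events.
The implied constants do not depend on $L$ or $N$.
Since $L^2e^{-\eta L}\to0$, the local lemma applies for large $L$, and Lemma~\ref{lem:slow} follows.
\end{proof}

The next lemma trades a decaying factor in a convergent series for a cut.
By a {\em length function} on a finitely generated free group $A$ we mean a nonempty finite sum of functions
$a\mapsto|\psi(a)|$, where the maps $\psi:A\to E$ are injective homomorphisms.

\begin{lemma}\label{lem:trade}
Consider finitely many triples $(A,\psi,f)$, where $A$ is a finitely generated free group,
$\psi:A\to E$ is an injective homomorphism, $f$ is a length function on $A$, and
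\begin{equation}\label{eq:hyp}
\sum_{a\in A}e^{-\eta f(a)-\eta|\psi(a)|}<\infty.
\end{equation}
Then there is an $R$--separated cut $D$ such that, for each of the triples and every tile group $W$ of $D$,
\[
\sum_{a\in\psi^{-1}(W)}e^{-\eta f(a)}<\infty.
\]
\end{lemma}
\begin{proof}
We identify each $A$ with $\psi(A)$, assume it is nontrivial, and fix a basis of it.
The word ``reduced'' will refer to this basis.
All constants are chosen to work for all of the triples.
Let $c_0$ be as in (F2), for $\psi$ and for the homomorphisms defining $f$.
Choose an integer
\[
c>c_0+c_0^2(2R+1+2c_0)
\]
so large that $f(aa')\ge f(a)+f(a')-c$ for all reduced products $aa'$; this is possible by (F2).

For an integer $b$, call $\beta\in A$ a {\em block} if $|\beta|_A=b$, and put
\[
w(\beta)=e^{-\eta(f(\beta)-c)},\qquad p(\beta)=e^{-\eta(|\beta|-2c)}.
\]
By (F2) and~\eqref{eq:hyp}, we can fix $b$ so large that
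\begin{equation}\label{eq:blocks}
|\beta|>2c\ \text{ and }\ w(\beta)\le\tfrac12\ \text{ for all blocks,}\qquad\sum_\beta w(\beta)p(\beta)\le\tfrac12.
\end{equation}
A {\em string} is a reduced product $\sigma=\beta_1\cdots\beta_j$ of $j\ge0$ blocks, and we set $w(\sigma)=\prod_iw(\beta_i)$.
For $y\in E$, the {\em core} of $(y,\beta)$ is the segment $[y,y\beta]$ of $T$ with $c$ edges removed from each end.
The string $\sigma$ is {\em open from $y$} if, for every $i$, the core of $(y\beta_1\cdots\beta_{i-1},\beta_i)$ contains no edge of $D$.
We need two properties of cores.
\begin{enumerate}[(a)]
\item If $a=a'\beta a''$ is a reduced product, then the core of $(ya',\beta)$ lies in $[y,ya]$.
\item If $\sigma\beta$ and $\sigma'\beta'$ are strings and $\sigma\ne\sigma'$, then the cores of $(y\sigma,\beta)$ and $(y\sigma',\beta')$
are at distance greater than $2R+1$.
\end{enumerate}
Property (a) holds because $ya'$ and $ya'\beta$ lie within $c_0$ of $[y,ya]$.
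For (b), assume that $\sigma'$ has at least as many blocks as $\sigma$, and that points $z,z'$ of the respective cores are within $2R+1$ of each other.
In the Cayley tree of $A$, choose vertices $a\in[\sigma,\sigma\beta]$ and $a'\in[\sigma',\sigma'\beta']$
so that $ya$ and $ya'$ are within $c_0$ of $z$ and $z'$.
The path from $a$ to $a'$ in that tree passes through $\sigma'$, so
\[
|\sigma'^{-1}a'|_A\le|a^{-1}a'|_A\le c_0(2R+1+2c_0).
\]
Then $z'$ is at distance less than $c$ from $y\sigma'$, contrary to the definition of the core.

Put $\theta=(2|S|+1)^{2c_0b}$.
Choose $k$ with $2^k>\theta$, and then $m$ with $k^22^{-m}\le1/2$.
For $y\in E$ and a large integer $n$, let
\[
X_y=\sum w(\sigma_1)\cdots w(\sigma_k),
\]
where the sum is over all $k$--tuples of strings of $m+n$ blocks that are open from $y$ and whose prefixes of $m$ blocks are pairwise distinct.
For a tuple with distinct prefixes, (b) applies to any two of the $kn$ cores that come after the prefixes.
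So~\eqref{eq:avoid} and~\eqref{eq:blocks} give
\[
\Eb X_y\le\Big(\sum_\beta w(\beta)\Big)^{km}\Big(\sum_\beta w(\beta)p(\beta)\Big)^{kn}=O(2^{-kn}).
\]
Thus the event $X_y\ge1/2$ has probability $O(2^{-kn})$.
It depends only on $Ny$ and the triple, and it is determined by the marks within distance $c_0b(m+n)+R+1$ of $y$.
Hence it shares a mark with $O(\theta^n)$ such events.
The implied constants do not depend on $n$ or $N$.
For large $n$, the local lemma provides a cut $D$ such that
\begin{equation}\label{eq:Xsmall}
X_y<\tfrac12\qquad\text{for all $y\in E$ and all of the triples.}
\end{equation}

Fix this $D$ and one triple. We claim that
\begin{equation}\label{eq:opensum}
\sum_{\sigma\text{ open from }y}w(\sigma)<\infty\qquad(y\in E).
\end{equation}
Call $(Ny,\beta)$ a {\em state} if the block $\beta$ is open from $y$.
Let $M$ be the finite matrix, indexed by states, whose entry from $(Ny,\beta)$ to $(Ny\beta,\beta')$ is $w(\beta')$ when $\beta\beta'$ is reduced,
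and whose other entries are zero.
It is enough to show that its spectral radius $\mu$ is less than $1$.

Suppose $\mu\ge1$.
By the Perron--Frobenius theorem, $Mv=\mu v$ for some nonnegative vector $v$ with largest entry $1$, attained at a state $(Ny,\beta_0)$, say.
Whenever $\beta_0\beta_1\cdots\beta_j$ is a string that is open from $y$, put
\[
\nu(\beta_1\cdots\beta_j)=\mu^{-j}\,w(\beta_1\cdots\beta_j)\,v(Ny\beta_0\cdots\beta_{j-1},\beta_j).
\]
For each $j$, this defines a probability measure on the strings of $j$ blocks that are open from $y\beta_0$.
These measures are consistent under taking prefixes, and $\nu\le w$.
In particular, each prefix of $m$ blocks has mass at most $2^{-m}$.
So $k$ independent samples of $m+n$ blocks have distinct prefixes with probability at least $1-k^22^{-m}\ge1/2$.
Since $\nu\le w$, we get $X_{y\beta_0}\ge1/2$, contradicting~\eqref{eq:Xsmall}.
This proves~\eqref{eq:opensum}.

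Finally, let $W=x^{-1}\Stab(C)x$ for a tile $C$, and let $\delta$ be the distance from $x$ to $C$.
For $a\in A\cap W$, the vertex $xa$ is also at distance $\delta$ from $C$.
So $[x,xa]$ lies in $C$, apart from at most $\delta$ edges at each end.
Fix an integer $L>c_0(\delta+c_0)$.
All but finitely many $a\in A\cap W$ are reduced products $a'\sigma a''$, where $\sigma$ is a string and $L\le|a'|_A,|a''|_A\le L+b$.
By (a) and (F2), the cores of $\sigma$, read from $xa'$, lie in $[x,xa]$ and at distance greater than $\delta$ from its ends.
Hence $\sigma$ is open from $xa'$.
Moreover, $e^{-\eta f(a)}\le e^{\eta c}w(\sigma)$.
There are only finitely many choices of $a'$ and $a''$, so~\eqref{eq:opensum} proves Lemma~\ref{lem:trade}.
\end{proof}

\medskip
\noindent{\em End of the proof of Theorem~\ref{thm:cuts}.}
Choose $\ell$ with $\eta\ell>\log(2|S|)$.
For any injective homomorphisms $\psi_1,\ldots,\psi_\ell:A\to E$, we then have
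\begin{equation}\label{eq:start}
\sum_{a\in A}\exp\Big(-\eta\sum_{i=1}^\ell|\psi_i(a)|\Big)\le\sum_{i=1}^\ell\sum_{a\in A}e^{-\eta\ell|\psi_i(a)|}
\le\ell\sum_{g\in E}e^{-\eta\ell|g|}<\infty.
\end{equation}

There is a finite set $\Ac$ of tuples $(A,\psi_1,\ldots,\psi_\ell)$, with $A$ finitely generated and free and each $\psi_i:A\to E$ injective,
that accounts for all chains in the following sense:
for every chain $g_1,\ldots,g_\ell$ there are a tuple in $\Ac$ and an element $a\in A$ with $\psi_i(a)$ conjugate to $g_i$ for all $i$.
We construct it by induction on the length of the chain, starting from $(E,\mathrm{id})$.
Suppose $(A,\psi_1,\ldots,\psi_i)$ and $a$ account for $g_1,\ldots,g_i$.
Then $\iota\psi_i(a)=x\,\iota'(g_{i+1})x^{-1}$ for some $\iota,\iota'\in\{\iota_-,\iota_+\}$ and $x\in F$.
After conjugating $a$ in $A$ and $g_{i+1}$ in $E$, we may assume by (F1) that $x$ belongs to a fixed finite set of double coset representatives.
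Replace $A$ by the finitely generated group $(\iota\psi_i)^{-1}(x\,\iota'(E)x^{-1})$, and define $\psi_{i+1}$ on it by
$\iota'\psi_{i+1}(\cdot)=x^{-1}\iota\psi_i(\cdot)x$.
This yields finitely many tuples, as required.

Now let $K$ be given.
We construct $R$--separated cuts $D_1',\ldots,D_K'$ and finite sets $\Dc_0,\ldots,\Dc_K$ of {\em data}
$(A,(\psi_i),(\kappa_i))$, where $(A,(\psi_i))$ is a tuple of the above kind and $\kappa_1,\ldots,\kappa_\ell\in\{1,\ldots,K\}$ are distinct,
with these properties.
\begin{enumerate}[(i)]
\item Every datum in $\Dc_j$ satisfies
\[
\sum_{a\in A}\exp\Big(-\eta|\psi_1(a)|-\eta\sum_{i:\,\kappa_i>j}|\psi_i(a)|\Big)<\infty.
\]
\item Suppose $g_1,\ldots,g_\ell$ is a chain, $\kappa_1,\ldots,\kappa_\ell$ are distinct, and $g_i$ survives $D'_{\kappa_i}$ whenever $\kappa_i\le j$.
Then there are a datum in $\Dc_j$ with these $\kappa_i$, an element $a\in A$ and an integer $r\ge1$ such that $\psi_i(a)$ is conjugate to $g_i^r$ for all $i$.
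\end{enumerate}
For $\Dc_0$, take all tuples in $\Ac$ with all choices of $(\kappa_i)$; then (i) follows from~\eqref{eq:start}.
Given $\Dc_{j-1}$, consider those of its data in which $\kappa_i=j$ for some, necessarily unique, index $i$.
Apply Lemma~\ref{lem:trade} to the triples $(A,\psi_i,f)$ with
\[
f(a)=|\psi_1(a)|+\sum_{i':\,\kappa_{i'}>j}|\psi_{i'}(a)|,
\]
and let $D_j'$ be the resulting cut.
By (F1), as $W$ ranges over its tile groups, the nontrivial groups $\psi_i^{-1}(W)$ form finitely many conjugacy classes in $A$.
Replace the datum by its restrictions to one group from each class.
Keep the other data unchanged.
The resulting set $\Dc_j$ satisfies (i) by the lemma.
It satisfies (ii) because, if $g_i$ survives $D_j'$, then a positive power of $\psi_i(a)$ lies in a tile group.

By (i), Lemma~\ref{lem:slow} applies to the groups $\psi_1(A)$ coming from $\Dc_K$.
Let $D_0'$ be the cut it provides, and put $D_\kappa=D_0'\cup D'_\kappa$.
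If every term $g_i$ of a chain survived $D_{\kappa_i}$, with the $\kappa_i$ distinct,
then by (ii) a nontrivial element of one of the groups $\psi_1(A)$ would survive $D_0'$.
This is impossible, and the theorem is proved.
\end{proof}

\section{Matching the tiles}
\label{sec:tiles}

We now use the cuts to make the two actions of $E$ on a suitable finite $F$--set agree on every tile.

By {\em virtually special} we mean virtually compact special in the sense of Haglund and Wise~\cite{HaW}.
Such a group has a finite index subgroup that embeds in a finitely generated right--angled Artin group, so it is residually finite.
A family $P_1,\ldots,P_m$ of subgroups is {\em malnormal} if $P_i\cap xP_jx^{-1}$ is trivial unless $i=j$ and $x\in P_i$.
We quote two results.
The first combines the theorems of Bestvina and Feighn~\cite{BF}, Kapovich~\cite{Ka} and Wise~\cite[Theorem~13.3]{Wi}.

\begin{thm}\label{thm:comb}
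Let $\Lambda$ be the fundamental group of a finite graph of groups whose vertex and edge groups are finitely generated and free.
Suppose that, for some $\ell$, no nontrivial element fixes a segment of $\ell$ edges in the Bass--Serre tree.
Then $\Lambda$ is hyperbolic and virtually special, and its vertex and edge groups are quasiconvex.
\end{thm}

The second is Wise's malnormal special quotient theorem (\cite[Theorem~12.2]{Wi}; see also~\cite{AGM}),
together with the injectivity statement of the Dehn filling theorem~\cite{Os}.

\begin{thm}\label{thm:MSQT}
Let $P_1,\ldots,P_m$ be a malnormal family of quasiconvex subgroups of a hyperbolic, virtually special group $\Lambda$.
There are finite index subgroups $\dot P_i\le P_i$ with the following property.
If, for each $i$, $N_i$ is a finite index normal subgroup of $P_i$ contained in $\dot P_i$,
then the quotient of $\Lambda$ by the normal closure of $\bigcup_iN_i$ is hyperbolic and virtually special, and each $P_i/N_i$ injects into it.
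\end{thm}

Since this quotient is residually finite, $\Lambda$ then has a finite index normal subgroup $\Lambda_0$ such that
\begin{equation}\label{eq:induce}
\Lambda_0\cap P_i=N_i\qquad(1\le i\le m).
\end{equation}

Groups will act on finite sets from the right.
The Schreier graph of an $E$--set $Y$ has an edge $(y,s)$ from $y$ to $ys$ for all $y\in Y$ and $s\in S$.
Fix a basis of $F$, and extend it by a letter $t$ to a basis of $G=F*\langle t\rangle$.
Schreier graphs of $F$--sets and $G$--sets refer to these bases.

\begin{prop}\label{prop:match}
For every $R\ge1$, there are a finite $E$--set $Y$ whose Schreier graph has girth greater than $R$,
a union $D$ of two $R$--separated sets of edges of that graph, a finite transitive $G$--set $\Omega$,
and a map $\rho:\Omega\to Y$, such that the following hold.
\begin{enumerate}[{\rm(i)}]
\item $\rho(\omega\,\iota_-(s))=\rho(\omega)s=\rho(\omega\,t\,\iota_+(s)\,t^{-1})$ for all $\omega\in\Omega$ and $s\in S$.
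\item If $(\rho(\omega),s)\notin D$, then $\omega\,\iota_-(s)\,t=\omega\,t\,\iota_+(s)$.
\item Let $Z$ be the Schreier graph of $\Omega$, with a $2$--cell attached for each of the equalities in {\rm(ii)}.
Then $\pi_1Z$ is torsion--free, hyperbolic and virtually special.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\ell$ be given by Theorem~\ref{thm:cuts}.
For an $F$--set $\Omega$, write $\Omega^\pm$ for the same set with $E$ acting through $\iota_\pm$.

\smallskip
\noindent{\em Step 1: colors.}
By M.\ Hall's theorem (see~\cite{St}), each of $\iota_\pm(E)$ is a free factor, and hence malnormal, in a finite index subgroup of $F$.
Let $F_0$ be a finite index normal subgroup of $F$ contained in both of these subgroups.
Then each of $\iota_\pm(E)\cap F_0$ is malnormal in $F_0$.

Let $\Omega_0=F_0\backslash F$.
Call the $E$--orbits in $\Omega_0^-$ {\em negative ports}, and those in $\Omega_0^+$ {\em positive ports}.
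The negative ports have a common size $n_-$, and the positive ports a common size $n_+$.
Taking $n_-n_+$ copies of $\Omega_0$, we can divide all of their ports into classes, called {\em colors},
each consisting of $n_+$ negative and $n_-$ positive ports.
Let $\Theta$ be the bipartite multigraph whose vertices are the copies and the colors, in which each port is an edge joining its copy to its color.
We replace $\Theta$ by a finite cover of girth greater than $2\ell$; this just means using more copies and more colors.
Number the colors $1,\ldots,K$, and let $\Omega_*$ be the disjoint union of the copies.

\smallskip
\noindent{\em Step 2: tiles.}
Let $D_1,\ldots,D_K$ be the cuts of Theorem~\ref{thm:cuts}.
Choose a finite index normal subgroup $N$ of $E$ that has no nontrivial element of length at most $R$
and preserves the $R$--separated cuts of which the $D_\kappa$ are unions.
Let $Y$ be the disjoint union of $K$ copies $Y_\kappa$ of $N\backslash E$, and let $D$ consist of the image of $D_\kappa$ in $Y_\kappa$, for each $\kappa$.
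Let $\Delta_\kappa$ be the Schreier graph of $Y_\kappa$ with the edges in $D$ removed.

By Hall's theorem again, there is a finite index normal subgroup $F_1$ of $F$, contained in $F_0$, with $\iota_\pm^{-1}(F_1)\subseteq N$.
Replacing each copy of $\Omega_0$ by $F_1\backslash F$, we get an $F$--set $\Omega$ that covers $\Omega_*$ with constant degree.
Let $\Omega^\pm_\kappa\subseteq\Omega^\pm$ be the preimage of the ports with color $\kappa$ and sign $\pm$.
Then $|\Omega_\kappa^-|=|\Omega_\kappa^+|$.
By the choice of $F_1$, there are $E$--equivariant maps $\rho_\pm:\Omega^\pm\to Y$ sending $\Omega_\kappa^\pm$ onto $Y_\kappa$.
Let $\Delta_\kappa^\pm$ be the Schreier graph of $\Omega_\kappa^\pm$ with the edges over $D$ removed.
Then
\begin{equation}\label{eq:degree}
\text{$\Delta_\kappa^-$ and $\Delta_\kappa^+$ cover $\Delta_\kappa$ with the same constant degree.}
\end{equation}
This remains true when $\Omega$ is replaced by a finite cover of constant degree and everything is pulled back.
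Each $\Delta_\kappa^\pm$ maps to the Schreier graph of the $F$--set $\Omega$, by sending the edge $(\omega,s)$ to the path from $\omega$ that reads $\iota_\pm(s)$.
These maps are $\pi_1$--injective on every component.

We will construct isomorphisms $\tau_\kappa:\Delta_\kappa^-\to\Delta_\kappa^+$ of covers of $\Delta_\kappa$, one color at a time,
passing to a cover of $\Omega$ at each stage.
Suppose $\tau_1,\ldots,\tau_j$ have been constructed, where $0\le j\le K$.
Form a complex $Z_j$ from the Schreier graph of $\Omega$ as follows.
For $\kappa\le j$, attach the cylinder $\Delta_\kappa^-\times[0,1]$ along both ends, using $\tau_\kappa$ to identify the second end with $\Delta_\kappa^+$.
For $\kappa>j$, attach each of the cylinders $\Delta_\kappa^\pm\times[0,1]$ along one end only.
The fundamental group $\Lambda$ of a component of $Z_j$ splits as a finite graph of finitely generated free groups.
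Each edge of its Bass--Serre tree $\Tc$ has a color, and the free ends of cylinders give vertices of valence one.

\smallskip
\noindent{\em Step 3: if a nontrivial $z\in\Lambda$ fixes a segment of $\Tc$, then the segment has fewer than $\ell$ edges, and their colors are distinct.}

Let $e_1,\ldots,e_m$ be the edges of the segment, and let $v_i$ be the vertex between $e_i$ and $e_{i+1}$.
Then $v_i$ lies over a copy of $\Omega_0$, and each of $e_i$ and $e_{i+1}$ is attached to it over a port of that copy.
So the segment determines a walk in $\Theta$ that visits the colors of $e_1,\ldots,e_m$ in turn.
We check that this walk does not backtrack.
It does not backtrack at the color of $e_i$, for $1<i<m$, because the two ends of $e_i$ lie over ports of opposite signs.

To treat $v_i$, identify the corresponding vertex space in the universal cover with the Cayley tree of $F$.
Then $z$ acts on it as an element of $F_0$.
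The lifts of the Schreier graph of $\Omega^\pm$ are the cosets $x\,\iota_\pm(E)$, each of which is a copy of $T$.
The edges of $\Tc$ at $v_i$ correspond to the tiles in these copies of $T$.
Suppose $e_i$ and $e_{i+1}$ lie over the same port.
Then their tiles lie in cosets $x\,\iota(E)$ and $xh\,\iota(E)$, with the same $\iota\in\{\iota_-,\iota_+\}$ and with $h\in F_0$.
Since $z$ preserves both cosets, $x^{-1}zx$ and $h^{-1}x^{-1}zxh$ both belong to $\iota(E)\cap F_0$.
Malnormality gives $h\in\iota(E)$, so the cosets coincide.
Both tiles then contain the axis of $z$ in this copy of $T$, so $e_i=e_{i+1}$, a contradiction.

Since $\Theta$ has girth greater than $2\ell$, the first $\min(m,\ell)$ edges have distinct colors $\kappa_i$.
In the cylinder under $e_i$, the element $z$ is represented by a loop that reads a nontrivial element $g_i\in E$.
This loop maps into $\Delta_{\kappa_i}$, so $g_i$ survives $D_{\kappa_i}$.
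Comparing these loops in the vertex spaces shows that $g_1,\ldots,g_m$ is a chain.
By Theorem~\ref{thm:cuts}, $m<\ell$, which completes Step~3.

It follows from Theorem~\ref{thm:comb} that $\Lambda$ is hyperbolic and virtually special, with quasiconvex edge groups.
It is torsion--free because its vertex groups are.

\smallskip
\noindent{\em Step 4: gluing the next color.}
Suppose $j<K$ and put $\kappa=j+1$.
By Step~3, the stabilizers of two distinct edges of $\Tc$ of color $\kappa$ intersect trivially.
So, as $\Delta$ ranges over those components of $\Delta_\kappa^-\sqcup\Delta_\kappa^+$ that lie in a given component of $Z_j$,
the groups $P_\Delta=\pi_1\Delta$ form a malnormal family of quasiconvex subgroups.
Let $\dot P_\Delta$ be the subgroups provided by Theorem~\ref{thm:MSQT}.

Let $C$ be a component of $\Delta_\kappa$.
For each $\Delta$ lying over $C$, in any component of $Z_j$, we may regard $P_\Delta$ as a finite index subgroup of $\pi_1C$.
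Choose a finite index normal subgroup $N_C$ of $\pi_1C$ contained in all of the corresponding groups $\dot P_\Delta$,
and let $\widehat C\to C$ be the associated cover.
By~\eqref{eq:induce}, each component of $Z_j$ has a finite regular cover in which, for all $C$ and all $\Delta$ over $C$,
every component of the preimage of $\Delta$ is isomorphic to $\widehat C$ as a cover of $C$.
Taking several disjoint copies of each of these covers, we obtain a cover of $Z_j$ of constant degree.

Replace $Z_j$ by this cover.
This replaces $\Omega$ by a cover of constant degree, and lifts $\tau_1,\ldots,\tau_j$.
Over each $C$, both $\Delta_\kappa^-$ and $\Delta_\kappa^+$ are now disjoint unions of copies of $\widehat C$.
By~\eqref{eq:degree}, the numbers of copies are equal.
Hence the isomorphism $\tau_\kappa$ exists.

\smallskip
When all colors have been glued, define $\omega t=\tau_\kappa(\omega)$ for $\omega\in\Omega_\kappa^-$, and let $\rho=\rho_-$.
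Then $t$ permutes $\Omega$ and $\rho_+(\omega t)=\rho(\omega)$, which gives (i).
Property (ii) says that the $\tau_\kappa$ are maps of graphs.
Finally, restrict to a single $G$--orbit.
Then $Z$ is a component of $Z_K$, and Step~3 gives (iii).
\end{proof}

\section{MF algebras}
\label{sec:MF}

In this section, Proposition~\ref{prop:match} is converted into an approximation in the operator norm.

A Hilbert space is {\em graded} by a group $\Gamma$ if it is given as a direct sum $H=\bigoplus_{\gamma\in\Gamma}H_\gamma$.
An operator on $H$ has {\em degree} $\gamma$ if it maps $H_{\gamma'}$ into $H_{\gamma\gamma'}$ for all $\gamma'$.
The first lemma says that, for an exact group, approximate representations that respect a grading automatically have the right norms.

\begin{lemma}\label{lem:fell}
Let $\Gamma$ be a countable exact group.
For each $k$, let $\Af_k$ be an MF algebra of operators on a nonzero $\Gamma$--graded Hilbert space, containing the identity,
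and let $\phi_k$ be a map from $\Gamma$ to the unitary group of $\Af_k$.
Suppose that, for all $\gamma,\gamma'\in\Gamma$, the operator $\phi_k(\gamma)$ has degree $\gamma$ for all large $k$, and
$\|\phi_k(\gamma\gamma')-\phi_k(\gamma)\phi_k(\gamma')\|\to0$.
Then $\Cr(\Gamma)$ is MF.
\end{lemma}
\begin{proof}
If $H$ is graded, define a unitary $V$ on $H\otimes\ell^2(\Gamma)$ by
$V(\xi\otimes\delta_{\gamma'})=\xi\otimes\delta_{\gamma\gamma'}$ for $\xi\in H_\gamma$.
If $a$ has degree $\gamma$, then $V(a\otimes1)V^*=a\otimes\lambda(\gamma)$.
So for finitely supported scalars $(x_\gamma)$ and large $k$,
\[
\Big\|\sum x_\gamma\phi_k(\gamma)\Big\|=\Big\|\sum x_\gamma\phi_k(\gamma)\otimes\lambda(\gamma)\Big\|.
\]
The maps $\phi_k$ define a unitary representation $\phi$ of $\Gamma$ in $Q=\prod_k\Af_k/\bigoplus_k\Af_k$.
Exactness means that, for minimal tensor products, $Q\otimes\Cr(\Gamma)$ is the quotient of $(\prod_k\Af_k)\otimes\Cr(\Gamma)$
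by $\bigoplus_k(\Af_k\otimes\Cr(\Gamma))$.
Taking the limit superior above, we therefore get
\[
\Big\|\sum x_\gamma\phi(\gamma)\Big\|=\Big\|\sum x_\gamma\phi(\gamma)\otimes\lambda(\gamma)\Big\|=\Big\|\sum x_\gamma\lambda(\gamma)\Big\|,
\]
where the last equality is Fell's absorption principle.
Thus $\Cr(\Gamma)$ embeds in $Q$, and Proposition~\ref{prop:perm} applies.
\end{proof}

The second lemma spreads out isolated errors.
Let $\Af$ be a $C^*$--algebra of operators on a $\Gamma$--graded Hilbert space, containing the identity.
Let $Y$ be a finite $E$--set, and let $(P_y)_{y\in Y}$ be projections in $\Af$, of degree $1$, whose sum is the identity.
Fix elements $\gamma_s\in\Gamma$ for $s\in S$.
A {\em connection} is a family $(u_s)_{s\in S}$ of unitaries in $\Af$ such that $u_s$ has degree $\gamma_s$ and $P_yu_s=u_sP_{ys}$ for all $y$.
Two connections $u$ and $v$ {\em agree} on the edge $(y,s)$ if $P_yu_s=P_yv_s$.

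\begin{lemma}\label{lem:berg}
Let $n\ge1$ and $R=2n+2$, and suppose the Schreier graph of $Y$ has girth greater than $R$.
Let $u$ and $v$ be connections that agree outside an $R$--separated set $D$ of edges, and suppose each $u_sv_s^*$ has finite order.
Then there is a unitary $g\in\Af$ of degree $1$ such that $\|gv_sg^*-u_s\|\le\pi/n$ for all $s\in S$.
\end{lemma}
\begin{proof}
For $e=(y,s)\in D$, let $B_e$ be the set of vertices that can be reached from $y$ by a path of length at most $n$ that does not use $e$.
By the hypotheses on girth and separation, the sets $B_e$ are pairwise disjoint, each spans a tree,
and $B_e$ contains no endpoint of an edge in $D$ other than $y$.

The element $P_yu_sv_s^*$ is a unitary of finite order in $P_y\Af P_y$, and it has degree $1$.
So it equals $P_y\exp(ih_e)$ for a self--adjoint $h_e\in P_y\Af P_y$ of degree $1$ with $\|h_e\|\le\pi$.
For $x\in B_e$, suppose the path from $y$ to $x$ in this tree reads $s_1^{\epsilon_1}\cdots s_d^{\epsilon_d}$, where $\epsilon_i=\pm1$.
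Put
\[
V_x=P_y\,u_{s_1}^{\epsilon_1}\cdots u_{s_d}^{\epsilon_d},\qquad
g_x=V_x^*\exp\big(i(1-d/n)h_e\big)V_x.
\]
Since $V_xV_x^*=P_y$ and $V_x^*V_x=P_x$, the element $g_x$ is a unitary in $P_x\Af P_x$, of degree $1$.
For $x$ outside all of the sets $B_e$, put $g_x=P_x$.
Let $g=\sum_xg_x$.

The norm of $gv_s-u_sg$ is the maximum over $x\in Y$ of $\|g_xv_s-u_sg_{xs}\|$.
There are three cases.
\begin{enumerate}[(a)]
\item If $(x,s)\in D$, then $g_xv_s=P_xu_s=u_sg_{xs}$.
\item If $x$ and $xs$ lie in the same $B_e$, then $V_{xs}=V_xu_s=V_xv_s$. Hence
\[
g_xv_s-u_sg_{xs}=V_x^*\big(\exp(i\alpha h_e)-\exp(i\alpha'h_e)\big)V_{xs}
\]
with $|\alpha-\alpha'|=1/n$, and this has norm at most $\pi/n$.
\item Otherwise, each of $x$ and $xs$ either lies in no $B_e$ or has $d=n$.
So $g_x=P_x$ and $g_{xs}=P_{xs}$, and the difference vanishes because $u$ and $v$ agree on $(x,s)$.\qedhere
\end{enumerate}
\end{proof}

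The source of our matrices is the theorem of Magee and Thomas~\cite{MT}:
every finitely generated right--angled Artin group has finite dimensional unitary representations
under which the norm of each element of the group algebra converges to its norm in the regular representation.
By Proposition~\ref{prop:perm}(ii), it follows that
\begin{equation}\label{eq:MT}
\text{$\Cr(\Lambda)$ is MF for every virtually special group $\Lambda$.}
\end{equation}
We also use that locally free countable groups are exact, and that a countable group acting on a tree with exact vertex stabilizers is exact
\cite[\S\S5.1--5.2]{BO}.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a countable group.
Suppose that a finite index subgroup of $\Gamma$ acts on a simplicial tree so that every vertex stabilizer is locally free.
Then $\Cr(\Gamma)$ is MF.
\end{thm}
\begin{proof}
\noindent{\em Step 1: HNN extensions.}
First suppose that
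\begin{equation}\label{eq: HNN}
\Gamma=\langle F,t\mid\iota_-(s)=t\,\iota_+(s)\,t^{-1}\ \ (s\in S)\rangle,
\end{equation}
with $E$, $F$ and $\iota_\pm$ as before.
Write $x\mapsto\bar x$ for the quotient map $G\to\Gamma$.
Its kernel is normally generated by the elements $z_s=\iota_-(s)\,t\,\iota_+(s)^{-1}t^{-1}$.

Fix $n$ and apply Proposition~\ref{prop:match} with $R=2n+2$.
Choose a base vertex and a spanning tree in the $1$--skeleton of $Z$.
For $\omega\in\Omega$, let $b_\omega\in\Gamma$ be the element read along the tree from the base vertex to $\omega$.
For $x\in G$, let $\alpha(\omega,x)\in\pi_1Z$ be the path from $\omega$ that reads $x$, closed up through the tree.
Then $\alpha(\omega,xx')=\alpha(\omega,x)\alpha(\omega x,x')$.
Reading loops defines a homomorphism $q:\pi_1Z\to\Gamma$, and
\begin{equation}\label{eq:q}
q(\alpha(\omega,x))=b_\omega\,\bar x\,b_{\omega x}^{-1}.
\end{equation}

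We next arrange that the errors have finite order.
Choose $m\ge1$ so that every $z_s^m$ acts trivially on $\Omega$.
The finitely many elements $\alpha(\omega,z_s^m)$ lie in $\ker q$.
Each nontrivial one lies in a maximal cyclic subgroup of the torsion--free hyperbolic group $\pi_1Z$.
Representatives $P_i$ of the conjugacy classes of these subgroups form a malnormal family of quasiconvex subgroups,
and $P_i\cap\ker q$ has finite index in $P_i$.
Apply Theorem~\ref{thm:MSQT} with $N_i=\dot P_i\cap\ker q$.
We get a virtually special quotient $\Lambda$ of $\pi_1Z$, through which $q$ factors, and in which every $\alpha(\omega,z_s^m)$ has finite order.
From now on, $\alpha$ takes its values in $\Lambda$.

Let $\Af_n=M_\Omega(\Cpx)\otimes\Cr(\Lambda)$, acting on $\ell^2(\Omega)\otimes\ell^2(\Lambda)$.
It is MF by~\eqref{eq:MT}.
Grade this Hilbert space by placing $\delta_\omega\otimes\delta_h$ in the summand indexed by $b_\omega^{-1}q(h)$.
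Using matrix units $e_{\omega,\omega'}$, define
\[
U(x)=\sum_{\omega\in\Omega}e_{\omega,\omega x}\otimes\lambda(\alpha(\omega,x))\quad(x\in G),\qquad
P_y=\sum_{\rho(\omega)=y}e_{\omega,\omega}\otimes1\quad(y\in Y).
\]
Then $U$ is a unitary representation of $G$, and $U(x)$ has degree $\bar x$ by~\eqref{eq:q}.
Put
\[
u_s=U(\iota_-(s)),\qquad v_s=U(t\,\iota_+(s)\,t^{-1}).
\]
These two unitaries have the same degree.
By Proposition~\ref{prop:match}(i), $u$ and $v$ are connections.
They agree outside $D$, because of the $2$--cells of $Z$.
Moreover, $u_sv_s^*=U(z_s)$ has finite order, since its $m$th power is diagonal with entries of finite order.

Write $D=D'\cup D''$, where $D'$ and $D''$ are $R$--separated.
Let $w$ be the connection that agrees with $u$ on $D'$ and with $v$ on all other edges.
Then $v$ and $w$ agree outside $D'$, while $w$ and $u$ agree outside $D''$.
The unitaries $w_sv_s^*$ and $u_sw_s^*$ have finite order, because each is a direct sum of blocks equal to $P_y$ or $P_yu_sv_s^*$.
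Two applications of Lemma~\ref{lem:berg} give a unitary $g\in\Af_n$ of degree $1$ such that
\[
\|gv_sg^*-u_s\|\le2\pi/n\qquad(s\in S).
\]

Define a representation $U_n$ of $G=F*\langle t\rangle$ by $U_n=U$ on $F$ and $U_n(t)=gU(t)$.
Then $U_n(x)$ still has degree $\bar x$, and $\|U_n(z_s)-1\|\le2\pi/n$.
Consequently, $\|U_n(x)-1\|\to0$ as $n\to\infty$ whenever $\bar x=1$.
Choose a lift $\tilde\gamma\in G$ of each $\gamma\in\Gamma$, and put $\phi_n(\gamma)=U_n(\tilde\gamma)$.
Lemma~\ref{lem:fell} shows that $\Cr(\Gamma)$ is MF.

\smallskip
\noindent{\em Step 2: finite graphs of finitely generated free groups.}
Let $\Gamma$ be the fundamental group of such a graph, with vertex groups $F_v$,
finitely generated edge groups $E_e$ and attaching maps $\iota_e^\pm$.
If every $E_e$ is trivial, then $\Gamma$ is free and~\eqref{eq:MT} applies.
Otherwise, let $E$ be the free product of the $E_e$.
Let $F$ be the free product of the $F_v$ and of a free group with two generators $x_e^-,x_e^+$ for each edge.
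The formulas
\[
\iota_\pm(g)=x_e^\pm\,\iota_e^\pm(g)\,(x_e^\pm)^{-1}\qquad(g\in E_e)
\]
define injective homomorphisms $E\to F$.
In the corresponding HNN extension~\eqref{eq: HNN}, replace each generator $x_e^+$ by $t_e=(x_e^-)^{-1}t\,x_e^+$.
The relations become $\iota_e^-(g)=t_e\,\iota_e^+(g)\,t_e^{-1}$.
So this HNN extension is the free product of a free group with the path group of the graph of groups,
and the latter contains $\Gamma$ \cite[\S I.5.1]{Se}.
By Step~1 and Proposition~\ref{prop:perm}(ii), $\Cr(\Gamma)$ is MF.

\smallskip
\noindent{\em Step 3: the general case.}
By Proposition~\ref{prop:perm}(ii), we may assume that $\Gamma$ itself acts on the tree, without inversions.
Passing to the subtree spanned by an orbit, we see that $\Gamma$ is the fundamental group of a countable graph of locally free groups.
Exhaust this graph by finite connected subgraphs, compatibly with a maximal tree.
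Exhaust the edge groups by finitely generated subgroups,
and the vertex groups by finitely generated subgroups containing the images of the chosen edge subgroups.
Comparing presentations shows that $\Gamma$ is the direct limit of a sequence of groups $\Gamma_k$ of the kind treated in Step~2.

Let $q_k:\Gamma_k\to\Gamma$ be the canonical maps, which need not be injective.
There are maps $\sigma_k:\Gamma\to\Gamma_k$ such that, for any $\gamma$ and $\gamma'$, we have
$q_k\sigma_k(\gamma)=\gamma$ and $\sigma_k(\gamma\gamma')=\sigma_k(\gamma)\sigma_k(\gamma')$ for all large $k$.
Grade $\ell^2(\Gamma_k)$ by the fibers of $q_k$.
Then Lemma~\ref{lem:fell} applies with $\Af_k=\Cr(\Gamma_k)$ and $\phi_k=\lambda\circ\sigma_k$.
\end{proof}

\begin{remark}\label{rem:compare}
In~\cite{CD}, the tiled set is a product of one tile with a multiplicity set,
and the two factors are put in general position by a matrix $1\otimes U$, where $U$ is a random permutation of the multiplicity set.
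Here each pair of matched tiles is joined by its own cylinder in $Z$, which imposes no relations except those within the tile.
The resulting stable letters play the part of $U$, and~\cite{MT} turns them into matrices.
The commutant is used a second time in Lemma~\ref{lem:berg}.
If $B_e$ is trivialized by means of the operators $V_x$, then $g$ looks locally like $1\otimes U$,
for a unitary $U$ that moves slowly from the error at $e$ to the identity.
This requires the errors to be far apart, and not merely few,
which is why Section~\ref{sec:cuts} uses the local lemma in place of an estimate of averages.
\end{remark}

\begin{cor}\label{cor:examples}
The algebra $\Cr(\Gamma)$ is MF when $\Gamma$ is any of the following:
\begin{enumerate}[{\rm(a)}]
\item a virtually torsion--free discrete subgroup of $\Aut(T_1)\times\Aut(T_2)$, for locally finite trees $T_1$ and $T_2$;
for example, one of the torsion--free simple groups of~\cite{BM};
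\item $SL_2(\Ints[1/p])$, for a prime $p$;
\item a countable group having a locally free normal subgroup with virtually free quotient; for example, a free--by--cyclic group
or the automorphism group of the free group of rank two;
\item an amalgamated free product or HNN extension of countable free groups, over arbitrary subgroups.
\end{enumerate}
\end{cor}
\begin{proof}
In (a), pass to a torsion--free subgroup of finite index.
The stabilizer of a vertex of $T_1$ then acts freely on $T_2$, so it is free.
In (b), the group acts on the Bruhat--Tits tree of $SL_2(\Rats_p)$ with vertex stabilizers isomorphic to the virtually free group $SL_2(\Ints)$
\cite[\S II.1.4]{Se}, and it has a torsion--free congruence subgroup.
In (c), a finite index subgroup acts, through its free quotient, on a Cayley tree.
In (d), use the Bass--Serre tree.
\end{proof}

The approximate representations cannot be replaced by representations in general.
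Indeed, finitely generated linear groups are residually finite, so every finite dimensional representation of a simple group in~(a) is trivial.

We end with the application for which the case of free groups was proved in~\cite{HT}.
The deduction goes back to Voiculescu, and we recall it briefly.

\begin{cor}
If $\Gamma$ is as in Theorem~\ref{thm:main} and is not amenable, then the semigroup $\operatorname{Ext}(\Cr(\Gamma))$ is not a group.
\end{cor}
\begin{proof}
A unital embedding of $\Cr(\Gamma)$ in $\prod_kM_{n(k)}(\Cpx)/\bigoplus_kM_{n(k)}(\Cpx)$
is also an embedding in the Calkin algebra of $\bigoplus_k\Cpx^{n(k)}$.
If its class were invertible, it would have a unital completely positive lift.
Compressing this lift to the diagonal blocks would show that $\Cr(\Gamma)$ is quasidiagonal.
By Rosenberg's theorem (see~\cite[\S7.1]{BO}), $\Gamma$ would then be amenable.
\end{proof}

\begin{thebibliography}{99}

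\bibitem{Ag} I.\ Agol, {\em The virtual Haken conjecture}, with an appendix by I.\ Agol, D.\ Groves and J.\ Manning,
Doc.\ Math.\ {\bf18} (2013), 1045--1087.

\bibitem{AGM} I.\ Agol, D.\ Groves and J.\ F.\ Manning, {\em An alternate proof of Wise's malnormal special quotient theorem},
Forum Math.\ Pi {\bf4} (2016), e1.

\bibitem{AS} N.\ Alon and J.\ H.\ Spencer, {\em The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{Be} I.\ D.\ Berg, {\em On approximation of normal operators by weighted shifts}, Michigan Math.\ J.\ {\bf21} (1974), 377--383.

\bibitem{BF} M.\ Bestvina and M.\ Feighn, {\em A combination theorem for negatively curved groups},
J.\ Differential Geom.\ {\bf35} (1992), 85--101.

\bibitem{BK} B.\ Blackadar and E.\ Kirchberg, {\em Generalized inductive limits of finite-dimensional $C^*$-algebras},
Math.\ Ann.\ {\bf307} (1997), 343--380.

\bibitem{BO} N.\ P.\ Brown and N.\ Ozawa, {\em $C^*$-algebras and finite-dimensional approximations},
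Grad.\ Stud.\ Math.\ 88, Amer.\ Math.\ Soc., 2008.

\bibitem{BM} M.\ Burger and S.\ Mozes, {\em Lattices in product of trees}, Publ.\ Math.\ IH\'ES {\bf92} (2000), 151--194.

\bibitem{CD} B.\ Collins and K.\ J.\ Dykema, {\em Free products of sofic groups with amalgamation over monotileably amenable groups},
M\"unster J.\ Math.\ {\bf4} (2011); arXiv:1003.1675.

\bibitem{ES} G.\ Elek and E.\ Szab\'o, {\em Sofic representations of amenable groups}, Proc.\ Amer.\ Math.\ Soc.\ {\bf139} (2011), 4285--4291.

\bibitem{FGS} S.\ P.\ Fisher, G.\ Gardam and P.\ S\'anchez-Peralta,
{\em Stable finiteness and combination theorems for Hughes-free embeddings}, arXiv:2611.34571.

\bibitem{GKMP} D.\ Gao, S.\ Kunnawalkam Elayavalli, A.\ Manzoor and G.\ Patchell,
{\em A new source of purely finite matricial fields}, preprint, 2026.

\bibitem{HT} U.\ Haagerup and S.\ Thorbj\o rnsen,
{\em A new application of random matrices: $\operatorname{Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann.\ of Math.\ {\bf162} (2005), 711--775.

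\bibitem{HaW} F.\ Haglund and D.\ T.\ Wise, {\em Special cube complexes}, Geom.\ Funct.\ Anal.\ {\bf17} (2008), 1551--1620.

\bibitem{HuW} J.\ Huang and D.\ T.\ Wise, {\em Stature and separability in graphs of groups}, arXiv:1904.06021.

\bibitem{Ka} I.\ Kapovich, {\em The combination theorem and quasiconvexity}, Internat.\ J.\ Algebra Comput.\ {\bf11} (2001), 185--216.

\bibitem{LM} L.\ Louder and M.\ Magee, {\em Strongly convergent unitary representations of limit groups},
with an appendix by W.\ Hide and M.\ Magee, J.\ Funct.\ Anal.\ {\bf288} (2025).

\bibitem{Ma} M.\ Magee, {\em Strong convergence of unitary and permutation representations of groups}, arXiv:2503.21619.

\bibitem{MT} M.\ Magee and J.\ Thomas, {\em Strongly convergent unitary representations of right-angled Artin groups}, arXiv:2308.00863.

\bibitem{Os} D.\ V.\ Osin, {\em Peripheral fillings of relatively hyperbolic groups}, Invent.\ Math.\ {\bf167} (2007), 295--326.

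\bibitem{Pa} L.\ P\u aunescu, {\em On sofic actions and equivalence relations}, J.\ Funct.\ Anal.\ {\bf261} (2011), 2461--2485.

\bibitem{RS} T.\ Rainone and C.\ Schafhauser, {\em Crossed products of nuclear $C^*$-algebras and their traces},
Adv.\ Math.\ {\bf347} (2019), 105--149.

\bibitem{Sc} C.\ Schafhauser, {\em Finite dimensional approximations of certain amalgamated free products of groups}, arXiv:2306.02498.

\bibitem{Se} J.-P.\ Serre, {\em Trees}, Springer, 1980.

\bibitem{St} J.\ R.\ Stallings, {\em Topology of finite graphs}, Invent.\ Math.\ {\bf71} (1983), 551--565.

\bibitem{TWW} A.\ Tikuisis, S.\ White and W.\ Winter, {\em Quasidiagonality of nuclear $C^*$-algebras}, Ann.\ of Math.\ {\bf185} (2017), 229--284.

\bibitem{Wi} D.\ T.\ Wise, {\em The structure of groups with a quasiconvex hierarchy},
Ann.\ of Math.\ Stud.\ 209, Princeton Univ.\ Press, 2021.

\end{thebibliography}

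\end{document}
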